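\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}

\title[Eigenvalue multiplicities on annuli]{Bounded multiplicities of Laplace eigenvalues on annuli and the cross-ratios of Bessel functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P05, 33C10, 11J91}
\keywords{eigenvalue multiplicity, annulus, Bourget's hypothesis, $E$-functions}

\begin{document}

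\begin{abstract}
By a theorem of Siegel, the Dirichlet eigenvalues of a disc have multiplicity at most $2$. On an annulus larger multiplicities occur. We prove that they are bounded on every annulus: with at most one exception, all Dirichlet eigenvalues have multiplicity at most $10$, and at most $6$ if the ratio of the radii is algebraic. This follows from a result for spherical shells of any dimension, which also covers Neumann and mixed boundary conditions and gives the exact growth exponent of their largest multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

Let $J_\nu$ and $Y_\nu$ be the Bessel functions of the first and second kind. The Dirichlet eigenvalues of the unit disc are the squares of the positive zeros of $J_0,J_1,J_2,\dots$. Bourget conjectured that no two of these functions have a positive zero in common, and this was proved by Siegel \cite{Siegel} (see also \cite{Watson}, \S15.28). Thus every eigenvalue of the disc has multiplicity $1$ or $2$.

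One can ask the same question for an annulus with radii $a<b$. Its Dirichlet eigenvalues are the numbers $\lambda=k^2$, with $k>0$, such that
\begin{equation}\label{cross}
J_n(ka)Y_n(kb)-J_n(kb)Y_n(ka)=0
\end{equation}
for some integer $n\geq0$. Here the literal analogue of Bourget's hypothesis is false, because eigenvalues belonging to different $n$ cross when $b/a$ varies. Crossings happen only for countably many ratios, but this says nothing about a given annulus, for instance the one with $b=2a$. For their role in the study of nodal domains see Bobkov \cite{Bobkov}.

The natural question is then whether the multiplicities are bounded on every annulus. This fails for other separable domains, such as the square. The published upper bounds we know of come from the remainder in Weyl's law. The work of Guo, M\"uller, Wang and Wang \cite{GMWW} gives $O(\lambda^{1/3})$, and a slightly smaller exponent for certain ratios. We answer the question in the affirmative.

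\begin{theorem}\label{thmplane}
The multiplicities of the Dirichlet eigenvalues of any planar annulus, with radii $a<b$, are bounded. More precisely:
\begin{enumerate}[\rm(1)]
\item if $b/a$ is transcendental, every eigenvalue has multiplicity at most $10$;
\item if $b/a$ is algebraic, every eigenvalue has multiplicity at most $6$, with at most one exception. There is no exception unless $b/a$ is totally real.
\end{enumerate}
\end{theorem}

We deduce this from a more general statement. Fix $d\geq2$ and $0<a<b$, and let $\Omega=\{z\in\R^d:a<|z|<b\}$. Write $r=|z|$. On each of the two boundary spheres we impose either the Dirichlet condition $u=0$ or a condition
\begin{equation}\label{robin}
r\partial_ru+\sigma u=0,\qquad \sigma\in\Qbar\cap\R .
\end{equation}
The two conditions may be different, and $\sigma=0$ gives the Neumann condition. For a positive eigenvalue $\lambda$ of $-\Delta$ on $\Omega$, let $\cN(\lambda)$ be the set of degrees of the spherical harmonics that occur in its eigenspace. We say that $\lambda$ is \emph{exceptional} if $a^2\lambda$ and $b^2\lambda$ are both algebraic.

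\begin{theorem}\label{thmmain}
Let $\Omega$ and the boundary conditions be as above.
\begin{enumerate}[\rm(1)]
\item There is at most one exceptional eigenvalue, and there is none if $d$ is odd.
\item If $\lambda$ is not exceptional, then $|\cN(\lambda)|\leq15$.
\item Suppose that both conditions are Dirichlet and that $\lambda$ is not exceptional. Then $|\cN(\lambda)|\leq5$, and $|\cN(\lambda)|\leq3$ if $b/a$ is algebraic.
\end{enumerate}
\end{theorem}

We do not expect these constants to be optimal. Note also that we do not bound the multiplicity of the exceptional eigenvalue, should it exist, independently of $\Omega$.

The closest earlier work is that of Lvovsky and Mangoubi \cite{LM}, who bounded the multiplicities for the clamped circular plate (see also \cite{MR}). They use recurrences to show that too many coincidences force the eigenvalue to be algebraic, and then apply the Siegel--Shidlovskii theory. We follow this general scheme, which goes back to Siegel's proof of Bourget's hypothesis. On an annulus there are two further difficulties. The equation \eqref{cross} involves two independent arguments $x=ka$ and $y=kb$, so a polynomial relation does not make them algebraic. Moreover, it involves $\log(y/x)$, which the theory of $E$-functions does not control.

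To deal with the first difficulty, we read \eqref{cross} as the equality of the points $[J_n(x):Y_n(x)]$ and $[J_n(y):Y_n(y)]$ of the projective line. The cross-ratio of four such points is a rational function of $x^2$. We show that the cross-ratios attached to any six orders generate the whole field of rational functions of $x^2$. The reason is that at $x=0$ the points collide in a deeply nested way, which cannot happen anywhere else. Hence six coincidences force $x$ and $y$ to be algebraic. For the second difficulty, we note that $\log(y/x)=\log(b/a)$ does not depend on the eigenvalue, so it can be eliminated between two exceptional eigenvalues.

In the last section we give two consequences and some examples.

\section{Reduction to statements on Bessel functions}

The classical facts on Bessel functions that we use can be found in \cite{Watson}. Let $\varepsilon=0$ if $d$ is even and $\varepsilon=1/2$ if $d$ is odd. By an \emph{order} we mean an element of $\varepsilon+\Z_{\geq0}$. We set $\theta=x\,\frac{d}{dx}$ and $v_\nu=(J_\nu,Y_\nu)$. Then
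\begin{equation}\label{bessel}
\theta^2v_\nu=(\nu^2-x^2)v_\nu,\qquad xv_{\nu+1}=\nu v_\nu-\theta v_\nu,\qquad \det(v_\nu,\theta v_\nu)=\frac2\pi .
\end{equation}
Let $\cA=(\Qbar\cap\R)\cup\{\infty\}$. For $\gamma\in\cA$ we define
\[
w^\gamma_\nu=(p^\gamma_\nu,q^\gamma_\nu)=
\begin{cases}\theta v_\nu+\gamma v_\nu&\text{if }\gamma\neq\infty,\\ v_\nu&\text{if }\gamma=\infty.\end{cases}
\]
By \eqref{bessel}, no branch of this vector vanishes at a point of $\C\setminus\{0\}$. We omit $\gamma$ from the notation when no confusion can arise.

We attach $\gamma=\infty$ to the Dirichlet condition and $\gamma=\sigma+1-d/2$ to \eqref{robin}. Let $\gamma$ and $\gamma'$ be attached to the inner and the outer sphere, respectively.

\begin{lemma}\label{lemsep}
Let $\lambda=k^2$ be an eigenvalue, with $k>0$, and let $h_n$ be the dimension of the space of spherical harmonics of degree $n$. Put $\nu=n+d/2-1$. Then $n\in\cN(\lambda)$ if and only if $w^\gamma_\nu(ka)$ and $w^{\gamma'}_\nu(kb)$ are proportional. The multiplicity of $\lambda$ is $\sum_{n\in\cN(\lambda)}h_n$.
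\end{lemma}

\begin{proof}
Expand an eigenfunction in spherical harmonics. The radial factor of a harmonic of degree $n$ is $r^{1-d/2}\ell(v_\nu(kr))$ for some linear form $\ell$ on $\C^2$. The boundary conditions say that $\ell$ vanishes on the non-zero vectors $w_\nu^\gamma(ka)$ and $w_\nu^{\gamma'}(kb)$. The space of such $\ell$ has dimension $1$ if these vectors are proportional, and $0$ otherwise.
\end{proof}

Our theorems will follow from the next two propositions.

\begin{proposition}\label{propalg}
Let $\gamma,\gamma'\in\cA$ and let $x,y$ be distinct positive real numbers. Suppose that $w_\nu^\gamma(x)$ and $w_\nu^{\gamma'}(y)$ are proportional for $M$ distinct orders $\nu$. Then $x$ and $y$ are algebraic in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $M=16$;
\item $M=6$ and $\gamma=\gamma'=\infty$;
\item $M=4$, $\gamma=\gamma'=\infty$ and $y/x$ is algebraic.
\end{enumerate}
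\end{proposition}

\begin{proposition}\label{proptr}
Let $\gamma,\gamma'\in\cA$ and $R>1$. Let $\Sigma$ be the set of pairs $(x,\nu)$, with $x>0$ and $\nu$ an order, such that $x$ and $Rx$ are algebraic and $w_\nu^\gamma(x)$ is proportional to $w_\nu^{\gamma'}(Rx)$.
\begin{enumerate}[\rm(a)]
\item If $\varepsilon=1/2$, then $\Sigma$ is empty.
\item If $\varepsilon=0$ and $(x_1,\nu_1),(x_2,\nu_2)\in\Sigma$, then $x_1=x_2$, and $w^\gamma_{\nu_1}(x_1)$ is proportional to $w^\gamma_{\nu_2}(x_1)$.
\end{enumerate}
\end{proposition}

\section{Cross-ratios and their expansion at the origin}

Fix $\gamma\in\cA$. By \eqref{bessel} and induction on $\nu$, there are polynomials $A_\nu,B_\nu$ with algebraic coefficients, depending on $\gamma$, such that
\begin{equation}\label{frame}
w_\nu=x^{\varepsilon-\nu}\left(A_\nu(x^2)\,v_\varepsilon+B_\nu(x^2)\,\theta v_\varepsilon\right).
\end{equation}
Hence, for orders $\mu<\nu$, the determinant
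\[
D_{\mu,\nu}=D^\gamma_{\mu,\nu}=\det(w_\mu,w_\nu)=p_\mu q_\nu-p_\nu q_\mu
\]
is a Laurent polynomial lying in $\frac2\pi x^{2\varepsilon-\mu-\nu}\,\Qbar[x^2]$.

In the rest of this section $\nu_1<\dots<\nu_K$ are orders, all different from $|\gamma|$. We abbreviate $D_{\nu_i,\nu_j}$ to $D_{ij}$. For $i<j<k<l$ we set
\[
\rho_{ijkl}=\rho^\gamma_{ijkl}=\frac{D_{ij}D_{kl}}{D_{ik}D_{jl}} .
\]
The next lemma shows that no $D_{ij}$ vanishes identically, so $\rho_{ijkl}$ belongs to $\Qbar(X)$, where $X=x^2/4$. To describe its expansion at $0$ we put
\[
e_\gamma(\nu)=\frac{\gamma+\nu}{\gamma-\nu},\qquad
f_\gamma(\nu)=\frac{2\nu}{\nu^2-1}\left(1+\frac{2(\gamma+1)}{\gamma^2-\nu^2}\right)
\]
for $\gamma\neq\infty$, while $e_\infty(\nu)=1$ and $f_\infty(\nu)=2\nu/(\nu^2-1)$.

\begin{lemma}\label{lemexp}
No $D_{ij}$ is identically zero, and
\begin{equation}\label{lead}
\rho_{ijkl}=\frac{e_\gamma(\nu_k)}{e_\gamma(\nu_j)}\cdot\frac{\Gamma(\nu_j)\Gamma(\nu_j+1)}{\Gamma(\nu_k)\Gamma(\nu_k+1)}\,X^{\nu_k-\nu_j}\left(1+\alpha X+O(X^2)\right)
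\end{equation}
for some constant $\alpha$. If $\nu_j-\nu_i\geq2$ and $\nu_l-\nu_k\geq2$, then $\alpha=f_\gamma(\nu_j)-f_\gamma(\nu_k)$. If $\gamma=\infty$, $\nu_j-\nu_i\geq2$ and $\nu_l-\nu_k=1$, then
\[
\alpha=f_\infty(\nu_j)-f_\infty(\nu_k)-\frac1{\nu_k(\nu_k+1)} .
\]
\end{lemma}

\begin{proof}
Let $x\to0^+$. We have
\[
J_\nu=\frac{(x/2)^\nu}{\Gamma(\nu+1)}\Big(1-\frac X{\nu+1}+o(X)\Big),\qquad
Y_\nu=-\frac{\Gamma(\nu)}{\pi}\Big(\frac2x\Big)^{\nu}\Big(1+\frac X{\nu-1}+o(X)\Big),
\]
the second formula being valid for $\nu\geq2$. Its leading term is correct for all $\nu>0$, and $Y_0=O(|\log x|)$. These expansions may be differentiated termwise. So, for finite $\gamma$ and $\nu\neq|\gamma|$, the expansions of $p_\nu$ and $q_\nu$ are obtained by replacing the last brackets with
\[
(\gamma+\nu)\Big(1-\frac{\gamma+\nu+2}{\gamma+\nu}\,\frac X{\nu+1}+o(X)\Big),\qquad
(\gamma-\nu)\Big(1+\frac{\gamma-\nu+2}{\gamma-\nu}\,\frac X{\nu-1}+o(X)\Big).
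\]
In all cases we find, for $\nu\geq 2$,
\begin{equation}\label{texp}
t_\nu:=\frac{p_\nu}{q_\nu}=-\frac{\pi\,e_\gamma(\nu)X^\nu}{\Gamma(\nu)\Gamma(\nu+1)}\left(1-f_\gamma(\nu)X+o(X)\right),
\end{equation}
and again the leading term is correct for all $\nu>0$.

Let $\mu<\nu$ be two of our orders. Then $p_\mu q_\nu$ is asymptotic to a non-zero multiple of $x^{\mu-\nu}$, while $p_\nu q_\mu=O(x^{\nu-\mu}|\log x|)$. Therefore $D_{\mu,\nu}=p_\mu q_\nu(1+o(1))$, and $D_{\mu,\nu}=p_\mu q_\nu(1+o(X))$ if $\nu-\mu\geq2$. It follows that $\rho_{ijkl}=(t_{\nu_k}/t_{\nu_j})(1+o(1))$, with $o(X)$ in place of $o(1)$ when the four relevant differences of orders are at least $2$. Since $\rho_{ijkl}$ is rational in $X$, \eqref{texp} gives all the claims except the last one.

Finally, for $\gamma=\infty$ and $\nu\geq1$, \eqref{bessel} and the expansions above give
\[
D_{\nu,\nu+1}=-\frac2{\pi x}=p_\nu q_{\nu+1}\Big(1-\frac X{\nu(\nu+1)}+o(X)\Big).
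\]
Using this for $D_{kl}$ we obtain the last claim.
\end{proof}

We now cancel the powers of $X$. For $1<i<j<k<K$ and a function $f$, define
\begin{gather*}
u_{ijk}=u^\gamma_{ijk}=\rho_{1ijK}^{\,\nu_k-\nu_j}\big/\rho_{1jkK}^{\,\nu_j-\nu_i}\in\Qbar(X),\\
\Delta_{ijk}(f)=(\nu_j-\nu_i)\big(f(\nu_k)-f(\nu_j)\big)-(\nu_k-\nu_j)\big(f(\nu_j)-f(\nu_i)\big).
\end{gather*}
Note that $\Delta_{ijk}(f)=0$ exactly when the three corresponding points of the graph of $f$ are collinear.

\begin{lemma}\label{lemu}
The function $u_{ijk}$ is regular and non-zero at $X=0$. Write
\[
u_{ijk}=u_{ijk}(0)\left(1+\beta_{ijk}X+O(X^2)\right).
\]
If $3\leq i<j<k\leq K-2$, then $\beta_{ijk}=\Delta_{ijk}(f_\gamma)$. If $\gamma=\infty$ and $K=6$, then $\beta_{345}>0$.
\end{lemma}

\begin{proof}
The first two claims are immediate from Lemma \ref{lemexp}. In the last case the same lemma gives $\beta_{345}=\Delta_{345}(f_\infty)+(\nu_4-\nu_3)\eta$, where $\eta$ is $0$ or $1/(\nu_5(\nu_5+1))$. This is positive because $f_\infty(\nu)=\frac1{\nu-1}+\frac1{\nu+1}$ is strictly convex for $\nu>1$.
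\end{proof}

\section{Orders of contact away from the origin}

For $x_0\in\C\setminus\{0\}$ and orders $\mu<\nu$ we set $\delta_{\mu,\nu}(x_0)=\ord_{x_0}D_{\mu,\nu}$. At infinity we normalize as follows:
\[
\delta_{\mu,\nu}(\infty)=\ord_\infty(xD_{\mu,\nu})\ \text{ if }\gamma=\infty,\qquad
\delta_{\mu,\nu}(\infty)=\ord_\infty(D_{\mu,\nu}/x)\ \text{ if }\gamma\neq\infty .
\]
The normalizing factors cancel in a cross-ratio. Thus, with the obvious abbreviation, at every $x_0\in\mathbb P^1(\C)\setminus\{0\}$ we have
\begin{equation}\label{ordrho}
\ord_{x_0}\rho_{ijkl}=\delta_{ij}+\delta_{kl}-\delta_{ik}-\delta_{jl}.
\end{equation}
The first lemma is a classical property of the Lommel polynomials.

\begin{lemma}\label{lemD}
Suppose $\gamma=\infty$. Then $\delta_{\mu,\nu}(x_0)\in\{0,1\}$ for every $x_0\in\mathbb P^1(\C)\setminus\{0\}$. The zeros of $D_{\mu,\nu}$ in $\C\setminus\{0\}$ are totally real algebraic numbers.
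\end{lemma}

\begin{proof}
The recurrence $v_{\nu+1}=(2\nu/x)v_\nu-v_{\nu-1}$ gives
\[
D_{\mu,\nu}=-\frac2{\pi x}L(1/x),\qquad L(T)=\det(T\Lambda-P)\in\Q[T].
\]
Here $\Lambda$ is the diagonal matrix with entries $2(\mu+1),\dots,2(\nu-1)$, the matrix $P$ has $1$ immediately above and below the diagonal and $0$ elsewhere, and an empty determinant is $1$. The roots of $L$ are the eigenvalues of $\Lambda^{-1/2}P\Lambda^{-1/2}$. This is a real symmetric tridiagonal matrix with non-zero entries next to the diagonal, so its eigenvalues are real and simple.
\end{proof}

\begin{lemma}\label{lemN}
Let $\gamma\in\cA$ and $x_0\in\mathbb P^1(\C)\setminus\{0\}$. Then all $\delta_{\mu,\nu}(x_0)$ are non-negative. Among any four orders there are two, $\mu<\nu$, with $\delta_{\mu,\nu}(x_0)\leq3$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemD} we can assume $\gamma\neq\infty$. Suppose first that $x_0=\infty$. As $x\to+\infty$ we have Hankel's expansion
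\[
J_\nu+iY_\nu=\sqrt{\frac2{\pi x}}\,e^{i(x-\nu\pi/2-\pi/4)}\Big(1+i\,\frac{4\nu^2-1}{8x}+O(x^{-2})\Big),
\]
which may be differentiated termwise. So $p_\nu+iq_\nu=(J_\nu+iY_\nu)\big(ix+\gamma-\frac12+O(x^{-1})\big)$, and
\[
D_{\mu,\nu}=\frac{2x}\pi(1+o(1))\,\sin\Big(-\frac{(\nu-\mu)\pi}2+\frac{\nu^2-\mu^2}{2x}+O(x^{-2})\Big).
\]
Hence $\delta_{\mu,\nu}(\infty)$ is $0$ or $1$ according as $\nu-\mu$ is odd or even.

Now let $x_0$ be finite, and suppose that there are four orders for which all six numbers $\delta_{\mu,\nu}(x_0)$ are at least $4$. Fix a branch of $\log x$ near $x_0$. Choose independent linear forms $\ell_1,\ell_2$ on $\C^2$ such that $\ell_2$ vanishes on none of the four vectors $w_\nu(x_0)$. The four functions $\tau_\nu=\ell_1(w_\nu)/\ell_2(w_\nu)$ then have the same derivatives at $x_0$ up to the third.

Put $Q_\nu=x^2-\nu^2+\gamma^2$. From \eqref{bessel} we get $\theta w_\nu=\gamma w_\nu-Q_\nu v_\nu$, so $\det(w_\nu,\theta w_\nu)=2Q_\nu/\pi$. Thus $\theta\tau_\nu(x_0)=0$ if and only if $Q_\nu(x_0)=0$. This can hold for at most one order, so it holds for none of the four. Differentiating once more,
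\[
\theta^2w_\nu-\frac{2x^2}{Q_\nu}\,\theta w_\nu+\Big(Q_\nu-\gamma^2+\frac{2\gamma x^2}{Q_\nu}\Big)w_\nu=0 .
\]
The Schwarzian derivative of a ratio of two independent solutions of $w''+g_1w'+g_0w=0$ is $2(g_0-g_1'/2-g_1^2/4)$. Hence the Schwarzian derivative of $\tau_\nu$ with respect to $\log x$ is twice
\[
Q_\nu-\gamma^2+\frac{2(\gamma+1)x^2}{Q_\nu}-\frac{3x^4}{Q_\nu^2}.
\]
At $x_0$ this takes the same value for the four orders. So the four distinct numbers $Q_\nu(x_0)$ are roots of the same monic cubic polynomial, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{propalg}}

The hypotheses are symmetric in $(x,\gamma)$ and $(y,\gamma')$, so we assume that $x$ is transcendental and look for a contradiction.

In case (a) we discard two orders so that the remaining $K=14$ are different from $|\gamma|$ and $|\gamma'|$. In cases (b) and (c) we keep all $K=M$ orders. We call them $\nu_1<\dots<\nu_K$. We have $w^{\gamma'}_{\nu_i}(y)=c_iw^\gamma_{\nu_i}(x)$ with $c_i\neq0$, hence $D_{ij}^{\gamma'}(y)=c_ic_jD_{ij}^\gamma(x)$. These numbers are non-zero, since $x$ is transcendental. Therefore
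\begin{equation}\label{eqrho}
\rho^\gamma_{ijkl}(x)=\rho^{\gamma'}_{ijkl}(y)\qquad\text{for all }i<j<k<l .
\end{equation}

In case (c) write $y=Rx$. As $R$ is algebraic, $\rho^\infty_{1234}(x)=\rho^\infty_{1234}(Rx)$ is an identity of rational functions. By \eqref{lead} we get $R^{2(\nu_3-\nu_2)}=1$, which is impossible for a positive $R\neq1$.

We turn to cases (a) and (b). The cross-ratios are non-constant and have algebraic coefficients. So \eqref{eqrho} shows that $y$ is transcendental and that $F=\Qbar(x,y)$ is a function field in one variable over $\Qbar$. Choose a place $\fp$ of $F/\Qbar$ at which $x$ vanishes, and let $y_0\in\mathbb P^1(\Qbar)$ be the value of $y$ at $\fp$.

\begin{lemma}
We have $y_0=0$.
\end{lemma}

\begin{proof}
By \eqref{lead} and \eqref{eqrho} there is a positive rational number $\kappa$ such that
\[
\ord_{y_0}\rho^{\gamma'}_{ijkl}=\kappa(\nu_k-\nu_j)\qquad\text{for all }i<j<k<l .
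\]
In particular $\kappa(\nu_{s+1}-\nu_s)$ is a positive integer for $2\leq s\leq K-2$, and so $\kappa(\nu_k-\nu_j)\geq k-j$. Suppose $y_0\neq0$, and let $\delta_{ij}$ refer to $\gamma'$ and $y_0$. These numbers are non-negative, so \eqref{ordrho} gives
\[
\delta_{ij}+\delta_{kl}\geq k-j .
\]
In case (b) we obtain $\delta_{12}+\delta_{56}\geq3$, against Lemma \ref{lemD}. In case (a), Lemma \ref{lemN} provides $i<j\leq4$ and $11\leq k<l$ with $\delta_{ij}+\delta_{kl}\leq6$, while $k-j\geq7$.
\end{proof}

We can now apply the expansions at the origin to both sides of \eqref{eqrho}. Put $X=x^2/4$ and $X'=y^2/4$. By \eqref{lead} they have the same order at $\fp$, so $X'/X$ has a finite non-zero value $\zeta$ at $\fp$.

\begin{lemma}
We have $\gamma=\gamma'$, and $\beta_{ijk}\neq0$ for some $1<i<j<k<K$.
\end{lemma}

\begin{proof}
In case (b) this is contained in Lemma \ref{lemu}, so consider case (a). By \eqref{eqrho} we have $u^\gamma_{ijk}(x)=u^{\gamma'}_{ijk}(y)$. Comparing the first two terms at $\fp$ and using Lemma \ref{lemu}, we find
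\[
\Delta_{ijk}(f_\gamma-\zeta f_{\gamma'})=0\qquad\text{for }3\leq i<j<k\leq12 .
\]
So there is a polynomial $g$ of degree at most $1$ such that $f_\gamma-\zeta f_{\gamma'}-g$ vanishes at the ten points $\nu_3,\dots,\nu_{12}$. This rational function has a numerator of degree at most $7$, hence it is zero. Since $\nu f_\gamma(\nu)$ and $\nu f_{\gamma'}(\nu)$ tend to $2$ as $\nu\to\infty$, we get $g=0$, $\zeta=1$ and $f_\gamma=f_{\gamma'}$.

By the definition of $f_\gamma$, either $\gamma=\gamma'$ or $\{\gamma,\gamma'\}=\{-1,\infty\}$. In the second case, since $\zeta=1$, the leading terms of \eqref{eqrho} give $e_{-1}(\nu_3)=e_{-1}(\nu_4)$. This is impossible because $e_{-1}$ is injective. Thus $\gamma=\gamma'$.

The same count of zeros shows that $f_\gamma$ does not agree with a polynomial of degree at most $1$ at ten points. So $\beta_{ijk}=\Delta_{ijk}(f_\gamma)\neq0$ for some $3\leq i<j<k\leq12$.
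\end{proof}

Take $i,j,k$ as in the lemma, and let $U$ be $u_{ijk}$ regarded as a rational function of $x^2/4$. Then $U$ is regular at $0$, its derivative there is non-zero, and $U(X)=U(X')$. If $X\neq X'$, the element $(U(X)-U(X'))/(X-X')$ of $F$ is zero, but its value at $\fp$ is the derivative of $U$ at $0$. Hence $X=X'$. This contradicts the fact that $x$ and $y$ are distinct and positive, and proves Proposition \ref{propalg}.

\section{Values of $E$-functions and proof of Proposition \ref{proptr}}

Suppose first that $\varepsilon=1/2$. We have $J_{1/2}+iY_{1/2}=-i\sqrt{2/(\pi x)}\,e^{ix}$. By \eqref{frame}, at a positive algebraic $x$ the number $p_\nu+iq_\nu$ is $\pi^{-1/2}e^{ix}$ times a non-zero algebraic number. If $(x,\nu)\in\Sigma$ and $y=Rx$, the quotient of the corresponding numbers at $y$ and at $x$ is real. Dividing it by its complex conjugate, we see that $e^{2i(y-x)}$ is algebraic. This contradicts the Hermite--Lindemann theorem and proves (a).

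From now on $\varepsilon=0$. Write $J=J_0$, and recall that
\begin{equation}\label{Y0}
\frac\pi2Y_0(z)=\Big(\log\frac z2+c\Big)J(z)+S(z),\qquad
S(z)=\sum_{m\geq1}\frac{(-1)^{m+1}}{m!^2}\Big(1+\frac12+\dots+\frac1m\Big)\Big(\frac z2\Big)^{2m},
\end{equation}
where $c$ is Euler's constant. Both $J$ and $S$ are $E$-functions, and \eqref{bessel} gives
\begin{equation}\label{system}
\theta^2J=-z^2J,\qquad\theta^2S=-z^2S-2\theta J,\qquad J^2+J\,\theta S-S\,\theta J=1 .
\end{equation}

We use the Siegel--Shidlovskii theorem in the following form (\cite{Shid}, Chapter 4). Suppose that a vector of $E$-functions solves a homogeneous linear differential system over $\Qbar(z)$, and let $z_0$ be a non-zero algebraic number which is not a pole of the system. Then the transcendence degree over $\Qbar$ of their values at $z_0$ equals the transcendence degree of the functions over $\C(z)$. The next lemma belongs to the classical theory (compare \cite{Siegel}, \cite{Kolchin} and \cite{Mahler}), and we recall its derivation.

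\begin{lemma}\label{lemind}
If $\xi_1,\dots,\xi_m$ are distinct positive algebraic numbers, then the $3m$ numbers $J(\xi_s)$, $\theta J(\xi_s)$, $S(\xi_s)$ are algebraically independent.
\end{lemma}

\begin{proof}
The equation satisfied by $v_0(\xi_sz)$ has differential Galois group $\mathrm{SL}_2$ over $\C(z)$ (see \cite{Kolchin}). Its exponential factors at infinity are $e^{\pm i\xi_sz}$, so no two of these $m$ equations become isomorphic after twisting by an equation of rank one. By the Goursat--Kolchin--Ribet criterion (\cite{Katz}, Proposition 1.8.2), the Galois group of their direct sum is $\mathrm{SL}_2^m$. In view of the Wronskian relations, the $3m$ functions $J(\xi_sz)$, $(\theta J)(\xi_sz)$, $Y_0(\xi_sz)$ are algebraically independent over $\C(z)$. As $\mathrm{SL}_2^m$ has no quotient isomorphic to the additive group, they remain so over $\C(z,\log z)$. By \eqref{Y0} we can then replace $Y_0$ with $S$.

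By \eqref{system}, the $4m$ functions obtained by evaluating $J,\theta J,S,\theta S$ at the $\xi_sz$ solve a system whose only finite pole is $0$. Therefore their values at $z=1$ generate a field of transcendence degree $3m$. In the same way, the four values at each $\xi_s$ have transcendence degree $3$. The last equation in \eqref{system} then forces $J(\xi_s)\neq0$, and expresses $\theta S(\xi_s)$ in terms of the other three values. The claim follows.
\end{proof}

Let $\xi$ be a positive algebraic number, and set $A=A_\nu(\xi^2)$, $B=B_\nu(\xi^2)$. These are algebraic and not both zero, so $p_\nu(\xi)\neq0$ by \eqref{frame} and Lemma \ref{lemind}. Using the Wronskian in \eqref{bessel} and \eqref{Y0}, we get
\[
\frac\pi2\,\frac{q^\gamma_\nu(\xi)}{p^\gamma_\nu(\xi)}=\log\frac\xi2+c+V^\gamma_\nu(\xi),\qquad
V^\gamma_\nu(\xi)=\frac{S(\xi)}{J(\xi)}+\frac B{J(\xi)\big(AJ(\xi)+B\,\theta J(\xi)\big)} .
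\]
Thus $(x,\nu)\in\Sigma$ implies $V^\gamma_\nu(x)-V^{\gamma'}_\nu(Rx)=\log R$. For two elements of $\Sigma$ we obtain
\begin{equation}\label{two}
V^\gamma_{\nu_1}(x_1)-V^\gamma_{\nu_2}(x_2)=V^{\gamma'}_{\nu_1}(Rx_1)-V^{\gamma'}_{\nu_2}(Rx_2).
\end{equation}
Suppose $x_1<x_2$. Then $x_1$ is smaller than each of $x_2,Rx_1,Rx_2$. So $S(x_1)$ occurs in exactly one term of \eqref{two}, and this contradicts Lemma \ref{lemind}. By symmetry $x_1=x_2$.

Let $(A_1,B_1)$ and $(A_2,B_2)$ now denote the pairs $(A,B)$ attached to $\nu_1$ and $\nu_2$, for $\gamma$ and $\xi=x_1$. The left-hand side of \eqref{two} is
\[
\frac{A_2B_1-A_1B_2}{\big(A_1J(x_1)+B_1\theta J(x_1)\big)\big(A_2J(x_1)+B_2\theta J(x_1)\big)},
\]
while the right-hand side only involves values at $Rx_1\neq x_1$. By Lemma \ref{lemind} we must have $A_2B_1=A_1B_2$. In view of \eqref{frame}, this proves (b).

\section{Proof of Theorems \ref{thmplane} and \ref{thmmain}}

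We start with Theorem \ref{thmmain}. For a positive eigenvalue $\lambda$, put $x=a\sqrt\lambda$, $y=b\sqrt\lambda$ and $R=b/a$. Then $\lambda$ is exceptional exactly when $x$ and $y$ are algebraic. In this case, by Lemma \ref{lemsep}, every $n\in\cN(\lambda)$ gives an element $(x,n+d/2-1)$ of $\Sigma$. So part (1) follows from Proposition \ref{proptr}. Parts (2) and (3) follow from Lemma \ref{lemsep} and Proposition \ref{propalg}.

For Theorem \ref{thmplane} we have $d=2$, so the multiplicity of $\lambda$ is at most $2|\cN(\lambda)|$. If $b/a$ is transcendental, no eigenvalue is exceptional. Thus Theorem \ref{thmmain} gives (1) and the first sentence of (2). Suppose now that $\lambda$ is exceptional and that $\cN(\lambda)$ contains two integers $\mu<\nu$. By Proposition \ref{proptr} we have $D^\infty_{\mu,\nu}(x)=0$, and then $D^\infty_{\mu,\nu}(y)=0$ by Lemma \ref{lemsep}. Lemma \ref{lemD} shows that $x$ and $y$ are totally real, and hence so is $b/a$. Finally, a single eigenvalue has finite multiplicity, so the multiplicities are bounded in all cases.

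\section{Some consequences and examples}

In higher dimension the multiplicities are unbounded because of the rotational symmetry. Our result shows that accidental coincidences do not change their order of growth.

\begin{corollary}
In the setting of Theorem \ref{thmmain}, every eigenvalue $\lambda\geq1$ has multiplicity $O(\lambda^{(d-2)/2})$, with a constant depending on $\Omega$ and on the boundary conditions. The exponent cannot be lowered.
\end{corollary}

\begin{proof}
By the variational principle, the least eigenvalue belonging to harmonics of degree $n$ lies between $n(n+d-2)/b^2-C$ and $n(n+d-2)/a^2+C$, with $C$ independent of $n$. Moreover, $h_n$ has exact order of growth $n^{d-2}$. The lower bound gives $h_n=O(\lambda^{(d-2)/2})$ for $n\in\cN(\lambda)$, and $|\cN(\lambda)|$ is bounded by Theorem \ref{thmmain}. The upper bound gives the optimality.
\end{proof}

The second consequence is that eigenfunctions of a planar annulus cannot avoid any measurable set of directions. For a measurable $E\subseteq[0,2\pi)$, let $\Omega_E$ be the set of points of $\Omega$ with argument in $E$.

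\begin{corollary}
There is an absolute constant $c_0>0$ with the following property. If $u$ is a Dirichlet eigenfunction of a planar annulus $\Omega$ whose eigenvalue is not exceptional, then for every measurable $E$ we have
\[
\int_{\Omega_E}|u|^2\geq c_0|E|^{19}\int_\Omega|u|^2 .
\]
\end{corollary}

\begin{proof}
We can assume $|E|>0$. By Theorem \ref{thmmain}, the restriction $g$ of $u$ to a circle centred at the origin is a trigonometric polynomial with at most $10$ terms. Nazarov's inequality \cite{Nazarov} states that a trigonometric polynomial with at most $m$ terms satisfies $\sum_n|\hat g(n)|\leq(C/|E'|)^{m-1}\sup_{E'}|g|$ for every $E'$ of positive measure, with $C$ absolute. We apply it to the subset $E'$ of $E$ on which $|g|^2\leq2|E|^{-1}\int_E|g|^2$, which has measure at least $|E|/2$. This gives $\int_E|g|^2\geq c_0|E|^{19}\int_0^{2\pi}|g|^2$, and we integrate over the radius.
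\end{proof}

Let us now check that the constant in Theorem \ref{thmplane} cannot be lowered to that of the disc. Take $b=1$, and let $\lambda_{n,m}(a)$ be the $m$-th Dirichlet eigenvalue belonging to the degree $n$. It depends continuously on $a$. As $a\to1$ it is asymptotic to $\pi^2m^2/(1-a)^2$, so eventually $\lambda_{4,1}<\lambda_{1,2}$. As $a\to0$ it tends to $j_{n,m}^2$, where $j_{n,m}$ is the $m$-th positive zero of $J_n$, and $j_{4,1}=7.58\ldots>j_{1,2}=7.01\ldots$. Hence some annulus has an eigenvalue of multiplicity at least $4$.

Finally, for special sets of degrees the cross-ratios give more than Theorem \ref{thmmain}. For $\gamma=\infty$ and four consecutive orders $\nu,\dots,\nu+3$, the four determinants defining $\rho_{1234}$ have no positive zero, and
\[
\rho_{1234}=\frac{x^2}{4(\nu+1)(\nu+2)} .
\]
This function is injective for $x>0$. Therefore no Dirichlet eigenvalue of any annulus or spherical shell, exceptional or not, belongs to four consecutive degrees.

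\begin{thebibliography}{GMWW21}

\bibitem[Bob18]{Bobkov}
V.~Bobkov, \emph{On exact Pleijel's constant for some domains}, Doc. Math. \textbf{23} (2018), 799--813.

\bibitem[GMWW21]{GMWW}
J.~Guo, W.~M\"uller, W.~Wang and Z.~Wang, \emph{The Weyl formula for planar annuli}, J. Funct. Anal. \textbf{281} (2021), 109063.

\bibitem[Kat90]{Katz}
N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem[Kol68]{Kolchin}
E.~R.~Kolchin, \emph{Algebraic groups and algebraic dependence}, Amer. J. Math. \textbf{90} (1968), 1151--1164.

\bibitem[LM22]{LM}
Y.~Lvovsky and D.~Mangoubi, \emph{Bounded multiplicity for eigenvalues of a circular vibrating clamped plate}, J. Differential Geom. \textbf{121} (2022), 369--383.

\bibitem[Mah68]{Mahler}
K.~Mahler, \emph{Applications of a theorem by A.~B.~Shidlovski}, Proc. Roy. Soc. London Ser. A \textbf{305} (1968), 149--173.

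\bibitem[MR]{MR}
D.~Mangoubi and D.~Rosenblatt, \emph{On multiplicity bounds for eigenvalues of the clamped round plate}, preprint.

\bibitem[Naz93]{Nazarov}
F.~L.~Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, Algebra i Analiz \textbf{5} (1993), no.~4, 3--66.

\bibitem[Shi89]{Shid}
A.~B.~Shidlovskii, \emph{Transcendental numbers}, de Gruyter Studies in Mathematics 12, de Gruyter, 1989.

\bibitem[Sie29]{Siegel}
C.~L.~Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss. Phys.-Math. Kl. (1929), no.~1.

\bibitem[Wat44]{Watson}
G.~N.~Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
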